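# Moments and convex optimization for hyperbolic systems with shocks: closing the relaxation gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a linear program (LP) on measures in finitely many variables that is exactly equivalent to a nonlinear hyperbolic system of conservation laws, including after shocks form. The result covers strictly hyperbolic systems in one space dimension with genuinely nonlinear or linearly degenerate fields and data of small total variation, in particular the compressible Euler equations. The LP adjoins two bounded weights per characteristic family to the state and imposes a weighted form of Kruzhkov's inequalities. Its feasible set projects onto the closed convex hull of the occupation measures of the admissible solutions. For rational fluxes, the associated semidefinite programming (SDP) bounds converge to the true value at an algebraic rate. We also prove that classical entropy constraints cannot achieve this: in isentropic gas dynamics, every shock is accompanied by spurious measure-valued solutions that satisfy all convex entropy inequalities.

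## 1 Introduction

This paper asks whether a nonlinear system of conservation laws can be replaced, without loss, by a linear problem on measures. Korda, Henrion and Lasserre [18] embedded polynomial PDEs into an LP over occupation measures and approximated that LP by the SDP hierarchy of [22]. Their main open question was whether the LP is equivalent to the PDE, that is, whether it admits only mixtures of true solutions. For equations of Euler type, they suggested adding entropy inequalities.

We answer this question for one-dimensional hyperbolic systems in the standard setting of their well-posedness theory. Entropy inequalities leave a gap even for a single weak shock. A different family of linear inequalities removes it.

The absence of a gap is known for first-order problems with a scalar unknown and convexity in the gradient [19], for jointly convex problems [15], and for scalar semilinear parabolic equations [24]. Gaps occur in vectorial variational problems [13, 19]. Measures on infinite-dimensional spaces give exact formulations of quasi-dissipative equations [10].

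For a scalar conservation law, DiPerna [12] showed that Kruzhkov's inequalities [20] force a measure-valued solution with Dirac data to remain a Dirac mass. This is the basis of the convergent hierarchies in [26, 8]. For systems with a convex entropy, the same conclusion holds while the solution is Lipschitz [4]. The lack of such a result beyond shocks is the obstacle to treating systems noted in [8, Remark 2.20]. Uniqueness theorems that allow shocks concern weak solutions with bounded variation [6] or strong traces [9], and feasible points of the LP need have neither. In several space dimensions, even weak entropy solutions are not unique [11]; see also the computations in [14].

The contributions are as follows:

- a family of weighted Kruzhkov inequalities for systems, satisfied by the admissible solution (Theorem 1);
- a DiPerna-type uniqueness and stability theorem for these inequalities, with no regularity assumption on the competing measure (Theorem 2);
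- an LP without relaxation gap, which also allows global optimization over parameters in the initial data (Theorem 3);
- an algebraic convergence rate for its SDP relaxations (Theorem 4);
- a gap for the LP with all convex entropy inequalities, for every shock of the $p$-system (Theorem 5).

To our knowledge, this is the first gap-free occupation measure formulation in finitely many variables for a general class of hyperbolic systems with shocks.

The weights come from the $L^1$ stability functional of Liu and Yang [25] and Bressan, Liu and Yang [7]. The combination of weights with an averaged matrix also appears in Hu and LeFloch [16]. Those works compare two solutions of bounded variation through a nonlocal functional. The new step is to factor the weight into one part per solution and to treat each part as a state variable. Each solution then satisfies local inequalities on its own, and these are linear in its occupation measure.

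Section 2 states the problem. Section 3 introduces the weighted occupation measures and proves that the LP is exact. Section 4 treats the SDP relaxations, Section 5 constructs the gap for classical entropies, and Section 6 concludes.

## 2 Problem statement

We consider the Cauchy problem
$$
\partial_t y+\partial_x f(y)=0,\qquad y(0,x)=y_0(x),\qquad y(t,x)\in\mathbb R^N, \tag{1}
$$
near a reference state, which we take to be the origin.

**Assumption 1.** The flux $f$ is smooth near $0$, the matrix $Df(0)$ has $N$ distinct real eigenvalues, and each characteristic field is genuinely nonlinear or linearly degenerate near $0$.

This includes the isentropic and full Euler equations of an ideal gas away from vacuum. No convex entropy is required.

For $y_0\in L^1(\mathbb R)$ of sufficiently small total variation, the *admissible solution* of (1) is the limit of front tracking approximations [5, 7]. It is also the vanishing viscosity limit [3]. It satisfies
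$$
\|y(t+s,\cdot+h)-y(t,\cdot)\|_{L^1}\le C(s+|h|),\qquad t,s\ge0,\ h\in\mathbb R. \tag{2}
$$
Throughout, $C$ denotes constants that may change from line to line.

Fix a smooth averaged (Roe) matrix [27], that is, a map $A$ with
$$
A(y,k)=A(k,y),\qquad A(y,y)=Df(y),\qquad A(y,k)(y-k)=f(y)-f(k).
$$
The average of $Df$ over the segment $[y,k]$ is one choice. If $f$ is rational, we take $A$ rational by symmetrizing the matrix of coordinatewise divided differences of $f$.

Let $\mathbf Y$ be the closed ball of small radius $\rho$ about $0$. For $y,k\in\mathbf Y$, the eigenvalues $\lambda_1(y,k)<\dots<\lambda_N(y,k)$ of $A(y,k)$ lie in fixed disjoint compact intervals $I_i\subset[-\Lambda,\Lambda]$. Normalize the eigenvectors $r_i(y,k)$ by $e_i\cdot r_i=1$, with fixed vectors $e_i$. For genuinely nonlinear fields, choose the sign of $e_i$ so that $\lambda_i(y,y)$ increases along $r_i$. Let $l_i(y,k)$ be the dual basis and put $q_i(y,k)=l_i(y,k)\cdot(y-k)$. Then
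$$
y-k=\sum_i q_ir_i,\qquad f(y)-f(k)=\sum_i\lambda_iq_ir_i. \tag{3}
$$
All these functions are smooth. The $q_i$ are antisymmetric in $(y,k)$, and the others are symmetric.

We work on the domain of determinacy
$$
\Omega=\{(t,x):0\le t\le T,\ |x|\le R-\Lambda t\},\qquad R>\Lambda T.
$$
The initial datum may depend on a design parameter $a$ in a nonempty compact basic semialgebraic set $\mathbf A\subset\mathbb R^{n_a}$. We assume that $y_0(a,x)$ vanishes for $|x|>R$ and agrees with a polynomial $y_{0,n}(a,x)$ on each interval $X_n$ of a fixed finite partition of $[-R,R]$. We also assume that the total variation of $y_0(a,\cdot)$ is at most $\delta$ for all $a$, with $\delta$ given by Theorem 1. Let $y_a$ be the corresponding admissible solution and let $L$ be a polynomial.

**Problem 1.** *Compute, by convex optimization,*
$$
p^\star=\inf_{a\in\mathbf A}J(a),\qquad J(a)=\int_\Omega L(a,t,x,y_a(t,x))\,dt\,dx. \tag{4}
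$$

If $\mathbf A$ is a single point, this is the evaluation of a functional of the solution. Upper bounds correspond to replacing $L$ by $-L$.

## 3 Weighted occupation measures

Let $\mathbf W=[1,2]^{2N}$ and $\mathbf Z=\mathbf Y\times\mathbf W$. For extended states $z=(y,w)$ and $z'=(k,b)$ in $\mathbf Z$, with weights $w=(w_i^\pm)$ and $b=(b_i^\pm)$, define
$$
E_i=w_i^+b_i^-[q_i]_++w_i^-b_i^+[q_i]_-,\qquad E(z,z')=\sum_iE_i,\qquad F(z,z')=\sum_i\lambda_iE_i.
$$
Here $[q]_\pm=\max(\pm q,0)$, and $q_i,\lambda_i$ are evaluated at $(y,k)$. The functions $E$ and $F$ are Lipschitz, linear in $w$, and **symmetric in $(z,z')$**. Moreover, $E$ is nondecreasing in $w$, and for some $c_0>0$,
$$
c_0|y-k|\le E\le C|y-k|,\qquad |F|\le\Lambda E. \tag{5}
$$
For $N=1$ and unit weights, $(E,F)$ is a multiple of Kruzhkov's entropy pair.

Write $\mathbf 2=(2,\dots,2)\in\mathbf W$. A measurable family $(\nu_{t,x})$ of probability measures on $\mathbf Z$ is a *weighted measure-valued solution* on $\Omega$ with datum $y_0$ if
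$$
\int_\Omega\!\int_{\mathbf Z}\big(\phi_tE(z,z')+\phi_xF(z,z')\big)\,d\nu_{t,x}(z)\,dt\,dx+\int_{-R}^R\phi(0,x)\,E\big((y_0(x),\mathbf 2),z'\big)\,dx\ge0 \tag{6}
$$
for all $z'\in\mathbf Z$ and all nonnegative $\phi\in C^1(\Omega)$.

### 3.1 Linear representation

We first examine one discontinuity. A *$j$-jump* is a pair of distinct states $y^L,y^R\in\mathbf Y$ with $y^R-y^L$ parallel to $r_j(y^R,y^L)$. It satisfies the Rankine–Hugoniot condition with speed $s=\lambda_j(y^R,y^L)$. It is *admissible* if field $j$ is linearly degenerate or if $q_j(y^R,y^L)<0$, which is the Lax condition.

The *strength* $\sigma$ of the jump may be any number within a fixed factor of $|y^R-y^L|$. Given $\kappa>0$, we call weights $w^L,w^R\in\mathbf W$ *compatible* with the jump if
$$
w_i^{\pm,R}-w_i^{\pm,L}=
\begin{cases}
\kappa\sigma,& i<j,\\
\pm\kappa\sigma,& i=j,\\
-\kappa\sigma,& i>j.
\end{cases} \tag{7}
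$$
In particular $\kappa\sigma\le1$.

**Lemma 1.** *There is $\kappa>0$ such that the following holds for all sufficiently small $\rho$. For every $j$-jump with compatible weights and every $z'\in\mathbf Z$, the production*
$$
P=(F-sE)(z^R,z')-(F-sE)(z^L,z')
$$
*satisfies $P\le0$ if the jump is admissible, and $P\le C\sigma^2$ otherwise.*

**Proof.** Constants in this proof do not depend on $\kappa$ or $\rho$. Superscripts $L,R$ denote evaluation at $(y^L,k)$ and $(y^R,k)$. By the Rankine–Hugoniot condition,
$$
G:=f(y^L)-f(k)-s(y^L-k)=f(y^R)-f(k)-s(y^R-k).
$$
Put $m_i=(\lambda_i-s)q_i$. By (3), $m_i^L=l_i^L\cdot G$ and $m_i^R=l_i^R\cdot G$. Hence
$$
|m_i^R-m_i^L|\le C\sigma|G|,\qquad |G|\le C\sum_i|m_i^L|,\qquad |q_i^L|+|q_i^R|\le C|G|\quad(i\ne j), \tag{8}
$$
where the last estimate uses the separation of the intervals $I_i$.

Write $P=\sum_iP_i$, where $P_i$ is the jump of $(\lambda_i-s)E_i$. We claim that for every $i$,
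$$
P_i\le-\kappa\sigma|m_i^L|+C(1+\kappa\rho)\sigma|G|, \tag{9}
$$
with an additional term $C\sigma^2$ if $i=j$ and the jump is not admissible.

*The families $i\ne j$.* On both sides, $\lambda_i-s$ has the sign $\epsilon$ of $i-j$. Therefore
$$
n^\pm:=(\lambda_i-s)[q_i]_\pm=\epsilon[\epsilon m_i]_\pm .
$$
By (7), both weights of family $i$ jump by $-\epsilon\kappa\sigma$. Thus
$$
P_i=\sum_\pm b_i^\mp\Big(-\epsilon\kappa\sigma\,n^{\pm,L}+w_i^{\pm,R}(n^{\pm,R}-n^{\pm,L})\Big)\le-\kappa\sigma|m_i^L|+C\sigma|G|.
$$

*The family $j$.* Abbreviate $q=q_j$ and $m=m_j$. We first show that
$$
\lambda_j^L-s=-\gamma^Lq^R+O(|G|),\qquad \lambda_j^R-s=-\gamma^Rq^L+O(|G|), \tag{10}
$$
where $0\le\gamma^L,\gamma^R\le C$, and $\gamma^L=\gamma^R=0$ for a linearly degenerate field. It suffices to prove the first formula, since the second follows by exchanging $L$ and $R$.

Suppose that the field is genuinely nonlinear. Let $\bar g$ be the average of $D_k\lambda_j(y^L,\cdot)$ over $[y^R,k]$. Then
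$$
\lambda_j^L-s=\lambda_j(y^L,k)-\lambda_j(y^L,y^R)=-\sum_iq_i^R\;\bar g\cdot r_i^R.
$$
By symmetry, $D_k\lambda_j(0,0)$ is half the gradient of $y\mapsto\lambda_j(y,y)$ at $0$. So $\gamma^L=\bar g\cdot r_j^R$ is positive for small $\rho$, and the other terms are $O(|G|)$ by (8).

Suppose that the field is linearly degenerate. The map $k\mapsto(q_i(y^R,k))_i$ is a diffeomorphism on a fixed neighborhood of $0$, with uniformly Lipschitz inverse. Hence there is $\tilde k$ with $q_i(y^R,\tilde k)=0$ for $i\neq j$ and $|k-\tilde k|\le C\sum_{i\ne j}|q_i^R|\le C|G|$. The states $y^L,y^R,\tilde k$ lie on one $j$-Hugoniot curve. For a linearly degenerate field this is an integral curve, and any two of its points are joined with the same speed. Thus $\lambda_j(y^L,\tilde k)=s$, which proves (10).

Multiplying (10) by $q^L$ and $q^R$ respectively gives
$$
m^L=-\gamma^Lq^Lq^R+O(|q^L||G|),\qquad m^R=-\gamma^Rq^Lq^R+O(|q^R||G|). \tag{11}
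$$
There are three cases. In the last two, $|q^L|+|q^R|=|q^R-q^L|\le C\sigma$.

(i) *$q^L$ and $q^R$ are both nonnegative or both nonpositive.* Only one weight contributes. In either case (7) and (8) give $P_j\le \beta\kappa\sigma m^L+C\sigma|G|$ for some $\beta\in[1,2]$. By (11), $m^L\le C\rho|G|$, and hence $m^L\le-|m^L|+C\rho|G|$. This gives (9).

(ii) *$q^R<0<q^L$.* Here $P_j=-\beta m^L-\beta'm^R$ with $\beta,\beta'\in[1,4]$. By (11), both $m^L$ and $m^R$ are at least $-C\sigma|G|$. Thus $P_j\le-|m^L|+C\sigma|G|$, and (9) follows from $\kappa\sigma\le1$.

(iii) *$q^L<0<q^R$.* By (11),
$$
|P_j|+|m^L|\le C\sigma|G|+C(\gamma^L+\gamma^R)\sigma^2 .
$$
This proves the claim for linearly degenerate fields and for nonadmissible jumps. The case cannot occur for an admissible genuinely nonlinear jump. Indeed,
$$
q^R-q^L=(l_j(0,0)+O(\rho))\cdot(y^R-y^L)=(1+O(\rho))\,q_j(y^R,y^L)<0 .
$$

Summing (9) and using (8), we obtain
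$$
P\le\big(-\kappa/C+C(1+\kappa\rho)\big)\sigma|G|,
$$
plus $C\sigma^2$ in the nonadmissible case. It remains to take $\kappa=2C^2$ and $\rho\le1/\kappa$. $\square$

From now on $\kappa$ and $\rho$ are fixed. We use the following standard facts about front tracking [5, Chapters 7 and 8]. For $y_0\in L^1$ of total variation at most $\delta$, with $\delta$ small, and for every $\varepsilon>0$, there is a piecewise constant approximation $y^\varepsilon$ with finitely many straight fronts and interactions, such that:

- **(F1)** Each physical front of family $j$ is of one of two types. It is either an admissible $j$-jump, or a rarefaction front of strength at most $\varepsilon$ whose states lie on a $j$-integral curve. Its speed is within $C\varepsilon$ of $\lambda_j(y^R,y^L)$. The remaining, nonphysical, fronts have a fixed speed and total size at most $\varepsilon$ at each time.
- **(F2)** The total strength of all fronts and $\|y^\varepsilon\|_\infty$ are at most $C\delta$. The Glimm potential $Q(t)\in[0,C\delta^2]$ is constant between interactions and does not increase at them. At an interaction, the total outgoing strength in each family exceeds the incoming one by at most $C_0$ times the drop of $Q$.
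- **(F3)** As $\varepsilon\to0$, $y^\varepsilon(0,\cdot)\to y_0$ in $L^1$, and $y^\varepsilon$ converges in $L^1_{\rm loc}$ to the admissible solution.

**Theorem 1.** *There is $\delta>0$ with the following property. If $y_0\in L^1(\mathbb R)$ has total variation at most $\delta$, then the admissible solution $y$ takes values in $\mathbf Y$. Moreover, there is a measurable $w:[0,\infty)\times\mathbb R\to\mathbf W$ such that $\nu_{t,x}=\delta_{(y(t,x),w(t,x))}$ satisfies (6), for all $T>0$ and $R>\Lambda T$.*

**Proof.** Consider the physical fronts of $y^\varepsilon(t,\cdot)$. Let $V_i^+(t,x)$ be the total strength of those of families $j\ge i$ to the left of $x$ and those of families $j<i$ to the right. Let $V_i^-(t,x)$ be the total strength of those of families $j>i$ to the left and those of families $j\le i$ to the right. Put
$$
w_i^{\pm,\varepsilon}(t,x)=1+\kappa\big(V_i^\pm(t,x)+NC_0Q(t)\big).
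$$
For small $\delta$, (F2) gives $w^\varepsilon\in\mathbf W$ and $|y^\varepsilon|\le\rho/2$.

The weights satisfy (7) across physical fronts and are constant across nonphysical ones. At an interaction time, all incoming and outgoing fronts lie on the same side of any $x$ other than the interaction point. By (F2), no weight increases at such $x$. Therefore $E(z^\varepsilon,z')$, with $z^\varepsilon=(y^\varepsilon,w^\varepsilon)$, can only jump down at interaction times.

We now bound the production $P$ at each front, using its actual speed.

- At an admissible jump, the jump of $E$ is $O(\sigma)$. Lemma 1 and the speed error give $P\le C\varepsilon\sigma$.
- At a rarefaction front, the Hugoniot and integral curves through $y^L$ are tangent. Moving $y^R$ by $O(\sigma^2)$ and the speed by $O(\varepsilon)$ therefore produces a $j$-jump in $\mathbf Y$. Lemma 1 and the Lipschitz continuity of $E,F$ give $P\le C\sigma^2+C\varepsilon\sigma\le C\varepsilon\sigma$.
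- At a nonphysical front, $P\le C|y^R-y^L|$.

The sum over all fronts is at most $C\varepsilon$ at each time. Integrate by parts on $\Omega$ against $\phi\ge0$. The terms on the top and lateral sides are nonnegative, since $E\ge0$ and $\Lambda E\pm F\ge0$. Using $w^\varepsilon(0,x)\le\mathbf 2$, we obtain
$$
\int_\Omega(\phi_tE+\phi_xF)(z^\varepsilon,z')\,dt\,dx+\int_{-R}^R\phi(0,x)E\big((y^\varepsilon(0,x),\mathbf2),z'\big)\,dx\ge-C\varepsilon T\|\phi\|_\infty .
$$
Along a subsequence, $w^\varepsilon$ converges weakly-$*$ on the half-plane to a $\mathbf W$-valued function $w$. This subsequence does not depend on $z'$, $\phi$ or $\Omega$. Since $y^\varepsilon$ converges strongly and $E,F$ are linear in the weights, the inequality passes to the limit. $\square$

### 3.2 Concentration

The symmetry of $E$ and $F$ now allows the doubling of variables of [20, 12].

**Theorem 2.** *Let $\nu$ be a weighted measure-valued solution on $\Omega$ with a measurable datum $y_0:[-R,R]\to\mathbf Y$. Let $\bar y$ be the admissible solution with a datum $\bar y_0$ as in Theorem 1. Then*
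$$
\int_\Omega\!\int_{\mathbf Z}|y-\bar y(t,x)|\,d\nu_{t,x}(y,w)\,dt\,dx\le CT\int_{-R}^R|y_0-\bar y_0|\,dx. \tag{12}
$$
*In particular, if $y_0=\bar y_0$ on $[-R,R]$, the $y$-marginal of $\nu_{t,x}$ is $\delta_{\bar y(t,x)}$ almost everywhere.*

**Proof.** Let $\bar z=(\bar y,\bar w)$ be given by Theorem 1. Let $\omega_\varepsilon\ge0$ be a standard mollifier with compact support in $(0,\varepsilon)\times(-\varepsilon,\varepsilon)$. For $s>0$ and $\xi\in\mathbb R$, put
$$
\phi^{s,\xi}(t,x)=(T-t)\,\omega_\varepsilon(s-t,\xi-x).
$$

Fix $(t,x)\in\Omega$ and $z=(y,w)\in\mathbf Z$. Apply Theorem 1 to $\bar z$ on a sufficiently large trapezoid, with constant state $z$ and test function $(s,\xi)\mapsto\omega_\varepsilon(s-t,\xi-x)$. This test function vanishes at $s=0$. By symmetry of $E$ and $F$,
$$
\iint\big(\partial_1\omega_\varepsilon\,E+\partial_2\omega_\varepsilon\,F\big)(z,\bar z(s,\xi))\,ds\,d\xi\ge0 .
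$$
We have $\phi^{s,\xi}_t=-\omega_\varepsilon-(T-t)\partial_1\omega_\varepsilon$ and $\phi^{s,\xi}_x=-(T-t)\partial_2\omega_\varepsilon$. Together with (5), this gives the pointwise inequality
$$
\iint\big(\phi_t^{s,\xi}E+\phi_x^{s,\xi}F\big)(z,\bar z(s,\xi))\,ds\,d\xi\le-c_0\iint\omega_\varepsilon(s-t,\xi-x)\,|y-\bar y(s,\xi)|\,ds\,d\xi. \tag{13}
$$

Now use (6) for $\nu$ with $z'=\bar z(s,\xi)$ and $\phi=\phi^{s,\xi}$, and integrate over $(s,\xi)$. By (13) and (5),
$$
\begin{aligned}
c_0\int_\Omega\!\int_{\mathbf Z}\!\iint\omega_\varepsilon(s-t,\xi-x)\,&|y-\bar y(s,\xi)|\,ds\,d\xi\,d\nu_{t,x}\,dt\,dx\\
&\le CT\int_{-R}^R\iint\omega_\varepsilon(s,\xi-x)\,|y_0(x)-\bar y(s,\xi)|\,ds\,d\xi\,dx .
\end{aligned}
$$
Let $\varepsilon\to0$ and use (2). $\square$

**Remark 1.** No variation bound or trace property is assumed for $\nu$. Even the conservation law (1) is a consequence of (6) for these data. Thus (6) characterizes the admissible solution among all $\mathbf Y$-valued measurable functions and Young measures. It is a different admissibility criterion from the classical one, and we make no claim about uniqueness of bounded weak solutions under classical entropy conditions.

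### 3.3 Infinite-dimensional linear program

The unknowns are a probability measure $\pi$ on $\mathbf A$ and a nonnegative *weighted occupation measure* $\mu$ on $\mathbf A\times\Omega\times\mathbf Z$. The LP is
$$
\begin{aligned}
\hat p=\inf\ &\int L(a,t,x,y)\,d\mu\\
\text{s.t. }&\text{the $(a,t,x)$-marginal of $\mu$ is }\pi\otimes dt\,dx,\\
&\int(\phi_tE+\phi_xF)(z,z')\,d\mu+\int\!\!\int_{-R}^R\phi(a,0,x)\,E\big((y_0(a,x),\mathbf2),z'\big)\,dx\,d\pi\ge0,
\end{aligned} \tag{14}
$$
where the inequality is imposed for all $z'\in\mathbf Z$ and all nonnegative $\phi\in C^1(\mathbf A\times\Omega)$.

Let $\mu_a$ be the occupation measure of $y_a$, that is, the image of $dt\,dx$ on $\Omega$ under $(t,x)\mapsto(a,t,x,y_a(t,x))$.

**Theorem 3.** *If $(\pi,\mu)$ is feasible in (14), then the $(a,t,x,y)$-marginal of $\mu$ is $\int\mu_a\,d\pi(a)$. Every probability measure $\pi$ on $\mathbf A$ occurs in a feasible pair. Hence these marginals form exactly the closed convex hull of $\{\mu_a:a\in\mathbf A\}$, and $\hat p=p^\star$. A feasible pair is optimal if and only if $\pi$ is concentrated on the global minimizers of $J$.*

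**Proof.** Disintegrate $\mu=\pi(da)\,dt\,dx\,\nu_{a,t,x}(dz)$ and test with products $\chi(a)\phi(t,x)$. For each pair $(\phi,z')$, inequality (6) holds for $\pi$-almost every $a$. Using a countable dense family of pairs, we find that $\nu_{a,\cdot,\cdot}$ is a weighted measure-valued solution with datum $y_0(a,\cdot)$ for $\pi$-almost every $a$. Theorem 2 gives the first assertion.

By Theorem 1, every Dirac mass $\pi=\delta_a$ occurs. The feasible set is convex and weakly-$*$ compact, because $a\mapsto y_0(a,\cdot)$ is continuous in $L^1$. Hence every $\pi$ occurs.

By (12), the map $a\mapsto\mu_a$ is continuous. Its mixtures therefore form the closed convex hull of its range, and $J$ is continuous. The remaining assertions follow from $\int L\,d\mu=\int J\,d\pi$. $\square$

## 4 Computable bounds using SDP relaxations

In this section $f$ and $A$ are rational. To make $E$ and $F$ polynomial, we add variables $\lambda_i\in I_i$, $u_i\in\mathbb R^N$ and $\eta_i^\pm\ge0$, subject to
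$$
y-k=\sum_iu_i,\qquad A(y,k)u_i=\lambda_iu_i,\qquad \eta_i^+-\eta_i^-=e_i\cdot u_i,\qquad\eta_i^+\eta_i^-=0 .
$$
After clearing denominators, these relations and $z,z'\in\mathbf Z$ define a compact basic semialgebraic set $\Gamma$. On $\Gamma$ we have $u_i=q_ir_i$ and $\eta_i^\pm=[q_i]_\pm$, and $\lambda_i=\lambda_i(y,k)$ whenever $u_i\neq0$. So $E$ and $F$ coincide with polynomials on $\Gamma$.

As in the scalar construction of [26], we treat the constant state $z'$ as an independent variable with Lebesgue distribution. In addition to $\pi$ and $\mu$, we use:

- a measure $\hat\mu$ on $\mathbf A\times\Omega\times\Gamma$;
- for each $n$, a measure $\hat\mu_n$ on the subset $K_n$ of $\mathbf A\times \overline{X_n}\times\Gamma$ where $z=(y_{0,n}(a,x),\mathbf2)$;
- a slack measure $\mu_{\rm s}$ on $\mathbf A\times\Omega\times\mathbf Z$, in the variables $(a,t,x,z')$.

The constraints are $\int d\pi=1$ and
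$$
\begin{gathered}
\int h\,d\mu=\int\!\!\int_\Omega h\,dt\,dx\,d\pi,\qquad
\int g\,d\hat\mu=\int\!\!\int_{\mathbf Z}g\,dz'\,d\mu,\qquad
\int g_n\,d\hat\mu_n=\int\!\!\int_{X_n}\!\int_{\mathbf Z}g_n\,dz'\,dx\,d\pi,\\
\int(\phi_tE+\phi_xF)\,d\hat\mu+\sum_n\int\phi|_{t=0}\,E\,d\hat\mu_n=\int\phi\,d\mu_{\rm s},
\end{gathered} \tag{15}
$$
for all polynomials $h(a,t,x)$, $g(a,t,x,z,z')$, $g_n(a,x,z')$ and $\phi(a,t,x,z')$.

Every feasible pair of (14) extends to a solution of (15). Indeed, $\hat\mu$ and $\hat\mu_n$ are obtained by lifting the prescribed marginals to $\Gamma$. The left side of the last equation is then a positive functional of $\phi$, and it defines $\mu_{\rm s}$.

Add a redundant ball constraint to the description of each support. The relaxation of degree $d$ replaces each measure by a vector of moments up to degree $d$, with positive semidefinite moment and localizing matrices. It keeps the equations in (15) whose integrands have degree at most $d$, and minimizes the moment expression for $\int L\,d\mu$. Denote the value of this SDP by $p_d$.

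We use the effective Putinar theorem of Baldi and Mourrain [2] in the following form. Let $K$ be a nonempty basic semialgebraic set whose description contains a ball constraint, and let $B$ be the cube circumscribed about that ball. There is a constant $C$ with this property: if a polynomial $P$ of degree at most $r$, $r\ge1$, satisfies $\min_KP\ge\epsilon\max_B|P|$ with $0<\epsilon\le1$, then $P$ belongs to the quadratic module of $K$ truncated at degree $C(r/\epsilon)^C$.

**Theorem 4.** *There are $C,\beta>0$, depending on the problem data but not on $d$, such that for all sufficiently large $d$,*
$$
p^\star-Cd^{-\beta}\le p_d\le p_{d+1}\le p^\star .
$$

**Proof.** The last two inequalities follow from the construction and Theorem 3. For the first, we approximate a dual certificate by polynomials, as in [17]. The certificate comes from a quantitative doubling argument in the manner of Kuznetsov [21].

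*Step 1: certificates.* Suppose that polynomials $\phi,g,g_n,h$ and a number $\gamma$ satisfy
$$
\begin{aligned}
\phi&\ge0&&\text{on }\mathbf A\times\Omega\times\mathbf Z,\\
g-\phi_tE-\phi_xF&\ge0&&\text{on }\mathbf A\times\Omega\times\Gamma,\\
g_n-\phi|_{t=0}\,E&\ge0&&\text{on }K_n,\\
L-h-\textstyle\int_{\mathbf Z}g\,dz'&\ge0&&\text{on }\mathbf A\times\Omega\times\mathbf Z,\\
\textstyle\int_\Omega h\,dt\,dx-\sum_n\int_{X_n}\int_{\mathbf Z}g_n\,dz'\,dx-\gamma&\ge0&&\text{on }\mathbf A .
\end{aligned} \tag{16}
$$
Suppose also that all terms have degree at most $d$, and that each left side lies in the corresponding quadratic module truncated at degree $d$. Apply to these five polynomials the moment functionals of $\mu_{\rm s},\hat\mu,\hat\mu_n,\mu,\pi$, respectively, and add. By (15), the result is $\int L\,d\mu-\gamma\ge0$. Thus $p_d\ge\gamma$.

*Step 2: a Lipschitz certificate.* Let $0<\varepsilon\le1/2$. Take a smooth nonnegative partition of unity $(\chi_i)$ on $\mathbf A$, obtained from a grid of mesh $\varepsilon$, and choose points $a_i\in\mathbf A\cap\operatorname{supp}\chi_i$. Let $\bar z_i=(y_{a_i},w_{a_i})$ be given by Theorem 1.

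For $\bar z\in\mathbf Z$, let $\theta(\cdot,\bar z)\ge0$ be a smooth bump of radius $\varepsilon^2$ about $\bar z$, normalized to have integral one over $\mathbf Z$. Since $\mathbf Z$ is a convex body, its $C^2$ norm is at most $\varepsilon^{-C}$. Let $M$ be a Lipschitz constant of $L$ in $y$. With $\phi^{s,\xi}$ as in the proof of Theorem 2, define
$$
\phi(a,t,x,z')=\frac{M}{c_0}\sum_i\chi_i(a)\iint\phi^{s,\xi}(t,x)\,\theta(z',\bar z_i(s,\xi))\,ds\,d\xi ,
$$
$$
g=\phi_tE+\phi_xF,\qquad g_n=\phi|_{t=0}\;E\big((y_{0,n}(a,x),\mathbf2),z'\big).
$$
The first three inequalities in (16) hold.

In $\int g\,dz'$, replacing $z'$ by $\bar z_i(s,\xi)$ inside $E$ and $F$ changes these functions by $O(\varepsilon^2)$. The first derivatives of $\phi^{s,\xi}$ have integrals $O(1/\varepsilon)$ over $(s,\xi)$. Therefore (13) gives
$$
\int_{\mathbf Z}g\,dz'\le-M\sum_i\chi_i(a)\iint\omega_\varepsilon(s-t,\xi-x)\,|y-y_{a_i}(s,\xi)|\,ds\,d\xi+C\varepsilon .
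$$
The fourth inequality in (16) consequently holds with
$$
h(a,t,x)=\sum_i\chi_i(a)\iint\omega_\varepsilon(s-t,\xi-x)\,L(a,t,x,y_{a_i}(s,\xi))\,ds\,d\xi-C\varepsilon .
$$

On the support of $\chi_i$ we have $|a-a_i|\le C\varepsilon$, and hence $\|y_0(a,\cdot)-y_0(a_i,\cdot)\|_{L^1}\le C\varepsilon$. Using (2) and (5), we find
$$
\int_\Omega h\,dt\,dx\ge\sum_i\chi_i(a)J(a_i)-C\varepsilon\ge p^\star-C\varepsilon,\qquad \sum_n\int_{X_n}\!\int_{\mathbf Z}g_n\,dz'\,dx\le C\varepsilon .
$$
So the fifth inequality holds with $\gamma=p^\star-C\varepsilon$.

*Step 3: polynomial approximation.* The sup norms and Lipschitz constants of $g,g_n,h$ are at most $\varepsilon^{-C}$, as is the $C^2$ norm of $\phi$ on any fixed box. Extend the Lipschitz functions to fixed boxes. By Jackson's theorem and its version for derivatives [1], polynomials of degree at most $\varepsilon^{-C}$ approximate $g,g_n,h$ uniformly, and $\phi$ in $C^1$, within $\varepsilon$.

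Add suitable multiples of $\varepsilon$ to the approximants of $\phi$, $g$ and $g_n$, in this order. Then subtract suitable multiples from the approximant of $h$ and from $\gamma$. All left sides in (16) are now at least $\varepsilon$, and still $\gamma\ge p^\star-C\varepsilon$. Their degrees and their sup norms on the relevant cubes are at most $\varepsilon^{-C}$.

The effective Putinar theorem places them in quadratic modules of degree at most $\varepsilon^{-C}$. Step 1 then gives $p_d\ge p^\star-C\varepsilon$ whenever $d\ge\varepsilon^{-C}$, which proves the theorem. $\square$

**Remark 2 (Recovery of the solution).** If $\mathbf A$ is a single point, apply Theorem 4 to each monomial in $(t,x,y)$ and to its negative. For every feasible point of the SDP, the corresponding moment is within $O(d^{-\beta})$ of the true one.

**Remark 3 (Complexity).** The largest measure involves $n_a+2+9N+N^2$ variables. This number is independent of the accuracy and of the number of shocks. For a fixed problem, SDPs of size polynomial in $1/\varepsilon$ therefore achieve accuracy $\varepsilon$. The exponent is large, and we do not claim that this formulation is practical without further reduction.

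## 5 The gap left by classical entropy inequalities

We now show that convex entropy inequalities cannot replace (6). Consider isentropic gas dynamics in Lagrangian coordinates,
$$
\tau_t-v_x=0,\qquad v_t+p(\tau)_x=0,\qquad p'<0<p'', \tag{17}
$$
with $p$ smooth, $y=(\tau,v)$ and $c=\sqrt{-p'}$. Write $y\preceq y'$ if $v'-v\ge|\int_\tau^{\tau'}c\,|$, and $y\prec y'$ if the inequality is strict. This is the componentwise order of the two Riemann invariants.

Take any admissible 1-shock, with left state $y_-$, right state $y_+$ and speed $-S<0$. Thus
$$
\ell:=\tau_--\tau_+>0,\qquad v_--v_+=S\ell,\qquad p(\tau_+)-p(\tau_-)=S^2\ell .
$$
The case of a 2-shock follows by reflection. The Cauchy–Schwarz inequality gives $y_+\prec y_-$.

Fix a compact interval $I$ in the domain of $p$ with $[\tau_+,\tau_-]$ in its interior, and put
$$
\mathcal R=\{y:\ y_+\preceq y\preceq y_-,\ \tau\in I\}.
$$
A *convex entropy pair* is a $C^2$ pair $(\eta,\psi)$ on a convex neighborhood of $\mathcal R$, with $\eta$ convex and $D\psi=D\eta\,Df$. Affine entropies are included, so the entropy inequalities contain the conservation laws.

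**Theorem 5.** *For the Riemann datum $(y_-,y_+)$, there are infinitely many self-similar Young measures $\nu$, supported on a finite subset of $\mathcal R$ and with Dirac initial data, such that*
$$
\partial_t\langle\nu,\eta\rangle+\partial_x\langle\nu,\psi\rangle\le0\quad\text{for every convex entropy pair,}
$$
*and such that the mean $\langle\nu,\tau\rangle$ differs from the shock solution on an open set.*

The proof rests on the fact that the dissipation of the shock,
$$
\mathcal D=(\psi+S\eta)(y_-)-(\psi+S\eta)(y_+),
$$
controls every convex entropy inside $\mathcal R$.

We recall Lax's identity [23]. Let $y(\cdot)$ be a curve starting at $y_+$, along which $f(y)-f(y_+)=s\,(y-y_+)$. Differentiation gives
$$
\big[(\psi-s\eta)(y)-(\psi-s\eta)(y_+)\big]'=s'\,\eta(y_+|y), \tag{18}
$$
where $\eta(y_+|y)=\eta(y_+)-\eta(y)-D\eta(y)(y_+-y)\ge0$.

We apply it to the Hugoniot curve from $y_+$ to $y_-$:
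$$
H(\tau)=\big(\tau,\ v_++\varsigma(\tau)(\tau-\tau_+)\big),\qquad \varsigma(\tau)^2=\frac{p(\tau_+)-p(\tau)}{\tau-\tau_+},\qquad s=-\varsigma .
$$
On $(\tau_+,\tau_-]$ we have $\varsigma>c$ and $\varsigma'<0$. The slope $dv/d\tau$ of $H$ is $(c^2+\varsigma^2)/(2\varsigma)>c$, so $H$ is strictly increasing for our order. Fix a point $y_*=H(\tau_*)$ with $\tau_+<\tau_*<\tau_-$.

**Lemma 2.** *Let $y=y_\pm$, or let $y\in\mathcal R$ with $y_+\prec y\prec y_-$. There is a constant $C_y$ such that*
$$
|\eta(y)|+|\psi(y)|\le C_y\,\mathcal D
$$
*for every convex entropy pair normalized by $\eta(y_*)=\psi(y_*)=0$ and $D\eta(y_*)=0$.*

**Proof.** Constants below do not depend on the pair. The entropy equation is $\eta_{\tau\tau}=c^2\eta_{vv}$, so convexity gives $|\eta_{\tau v}|\le c\,\eta_{vv}$. Along any path with $\dot v\ge c|\dot\tau|$,
$$
c\,\dot\eta_v\pm\dot\eta_\tau=(c\,\eta_{vv}\pm\eta_{\tau v})(\dot v\pm c\,\dot\tau)\ge0,\qquad\text{hence}\qquad|\dot\eta_\tau|\le c\,\dot\eta_v. \tag{19}
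$$
Any two points $y\preceq y'$ of $\mathcal R$ are joined by such a path of bounded length within their order interval in $\mathcal R$. One can take a characteristic arc followed by a segment with $\tau$ constant. Consequently,
$$
|D\eta(y')-D\eta(y)|\le C\big(\eta_v(y')-\eta_v(y)\big). \tag{20}
$$

Put $U(\tau)=\eta_v(H(\tau))$ and $B(\tau)=\eta(y_+|H(\tau))$. By (19), $U$ is nondecreasing, and
$$
B'=(\tau-\tau_+)\Big(\frac{d}{d\tau}\eta_\tau(H)+\varsigma\,U'\Big)\ge(\tau-\tau_+)(\varsigma-c)\,U'\ge0 .
$$
By (18), $\mathcal D=\int_{\tau_+}^{\tau_-}|\varsigma'|\,B\,d\tau$. Fix $\tau_+<\tau_1<\tau_2<\tau_-$. On $[\tau_1,\tau_-]$, the function $|\varsigma'|$ is bounded below and $U-U(\tau_1)\le CB$. Using also the monotonicity of $U$ and $B$, we obtain
$$
\int_{\tau_1}^{\tau_-}\big(U-U(\tau_1)\big)\,d\tau\le C\mathcal D,\qquad U(\tau_2)-U(\tau_1)\le C\mathcal D,\qquad B(\tau_*)\le C\mathcal D, \tag{21}
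$$
with constants depending on $\tau_1,\tau_2,\tau_*$.

If $y_+\prec y\prec y_-$, choose $\tau_1<\tau_*<\tau_2$ with $H(\tau_1)\preceq y\preceq H(\tau_2)$. By (20), (21) and $D\eta(y_*)=0$, we have $|D\eta|\le C\mathcal D$ on this order interval in $\mathcal R$. Integrating $D\eta$ and $D\psi=D\eta\,Df$ from $y_*$ to $y$, by way of $H(\tau_1)$, gives the claim.

For $y=y_-$, integrate along $H$ from $\tau_*$. Use (20) and the first bound in (21) with $\tau_1=\tau_*$.

For $y=y_+$, the normalization gives $\eta(y_+)=B(\tau_*)\le C\mathcal D$. Integrating (18) up to $\tau_*$ shows that $-(\psi+\varsigma(\tau_*)\eta)(y_+)\in[0,\mathcal D]$, which bounds $\psi(y_+)$. $\square$

**Proof of Theorem 5.** We use a piecewise constant fan, as in [11].

*Step 1: the support.* For a small fixed $\Delta>0$, put
$$
y_\sharp=(\tau_+-\Delta,\ v_++S_\sharp\Delta),\qquad S_\sharp^2\Delta=p(\tau_+-\Delta)-p(\tau_+),\qquad S_\sharp>0 .
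$$
The states $y_\sharp$ and $y_+$ form a 2-shock of speed $S_\sharp$. Since $S_\sharp$ increases with $\Delta$, (18) shows that this shock satisfies all convex entropy inequalities. Put also
$$
y_1=(\tau_+,v_++\Delta),\qquad y_2=(\tau_-,v_--\Delta).
$$
For small $\Delta$, the points $y_\sharp,y_1,y_2,y_*$ lie in $\mathcal R$, strictly between $y_+$ and $y_-$. For $y_+\prec y_\sharp$ this is again the Cauchy–Schwarz inequality. Lemma 2 therefore applies on all of
$$
\mathcal S=\{y_-,y_+,y_\sharp,y_1,y_2,y_*\}.
$$

Let $\Phi(y)=(\tau,v,p(\tau))$ and $\Phi_0=\frac12(\Phi(y_-)+\Phi(y_+))$. We claim that $\Phi_0$ is interior to the convex hull of $\Phi(\mathcal S)$ in $\mathbb R^3$.

Consider an affine function that is nonnegative on $\Phi(\mathcal S)$ and zero at $\Phi_0$. It vanishes at both $\Phi(y_\pm)$, so it has the form $\alpha_1G_1+\alpha_2G_2$, where
$$
G_1=v-v_+-S(\tau-\tau_+),\qquad G_2=p-p(\tau_+)+S^2(\tau-\tau_+).
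$$
At $y_1$ and $y_2$, the values of $(G_1,G_2)$ are $(\Delta,0)$ and $(-\Delta,0)$, so $\alpha_1=0$. Strict convexity of $p$ gives $G_2(y_*)<0<G_2(y_\sharp)$, so $\alpha_2=0$. This proves the claim.

*Step 2: conservation.* For small $\theta>0$, put $\vartheta=\theta\Delta$, $\alpha=(\ell+\vartheta)/2$, and
$$
\nu^+=(1-\theta)\delta_{y_+}+\theta\,\delta_{y_\sharp},\qquad
S_{1,2}=\frac{S\ell-S_\sharp\vartheta\pm(S+S_\sharp)\sqrt{\ell\vartheta}}{\ell+\vartheta}.
$$
Then $S_1>S_2>0$, both speeds tend to $S$ as $\theta\to0$, and
$$
\alpha(S_1+S_2)=S\ell-S_\sharp\vartheta,\qquad\alpha(S_1^2+S_2^2)=S^2\ell+S_\sharp^2\vartheta .
$$
Define $\Phi_\theta=\Phi(y_-)+\alpha(-1,-S_1,S_1^2)$. The two identities above give
$$
\langle\nu^+,\Phi\rangle-\Phi_\theta=\alpha(-1,-S_2,S_2^2). \tag{22}
$$

As $\theta\to0$, $\Phi_\theta$ tends to the interior point $\Phi_0$. We can therefore write $\Phi_\theta=(1-\epsilon_\theta)\Phi_0+\epsilon_\theta\Phi'$, with $\Phi'$ in the convex hull of $\Phi(\mathcal S)$ and $\epsilon_\theta\to0$. Hence there are probability measures $\nu^0$ on $\mathcal S$ with
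$$
\langle\nu^0,\Phi\rangle=\Phi_\theta,\qquad \nu^0\to\tfrac12(\delta_{y_-}+\delta_{y_+})\quad\text{as }\theta\to0 .
$$
Set
$$
\nu_{t,x}=\begin{cases}
\delta_{y_-},&x<-S_1t,\\
\nu^0,&-S_1t<x<-S_2t,\\
\nu^+,&-S_2t<x<S_\sharp t,\\
\delta_{y_+},&x>S_\sharp t.
\end{cases}
$$
The definition of $\Phi_\theta$ and (22) are the averaged Rankine–Hugoniot conditions on the first two rays. On the third ray, the jump is $\theta$ times that of the 2-shock, so all required conditions hold there. The initial trace is the prescribed Dirac mass.

*Step 3: entropy inequalities.* Since conservation holds, we may subtract an affine pair and normalize $(\eta,\psi)$ as in Lemma 2. The productions on the first two rays are
$$
\langle\nu^0-\delta_{y_-},\ \psi+S_1\eta\rangle\qquad\text{and}\qquad\langle\nu^+-\nu^0,\ \psi+S_2\eta\rangle .
$$
Each equals $-\mathcal D/2+o(1)\max_{\mathcal S}(|\eta|+|\psi|)$ as $\theta\to0$, where $o(1)$ does not depend on the pair. By Lemma 2, both are at most $-\mathcal D/4\le0$ for all sufficiently small $\theta$, simultaneously for all pairs.

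Finally, on $0<x<S_\sharp t$ the mean of $\tau$ is $\tau_+-\theta\Delta$, whereas the shock solution has $\tau=\tau_+$. $\square$

**Remark 4.** Sufficiently weak shocks fall within the setting of Section 2, with $\mathcal R\subset\mathbf Y$. By density of polynomials, there is then a cost $L=h(t,x)\tau$, with $h$ polynomial, for which the LP with all convex entropy constraints has value strictly below $p^\star$. Imposing the sharp upper and lower bounds on both Riemann invariants does not help, because $\nu$ is supported in $\mathcal R$. On the same instance, the LP (14) is exact.

## 6 Conclusion

For one-dimensional hyperbolic systems with small-variation data, adjoining $2N$ bounded weights to the state yields an LP that admits only mixtures of admissible solutions. Its SDP relaxations give convergent bounds at an algebraic rate, without a space-time grid and without prior knowledge of the shock pattern. Classical entropy inequalities fail to give such a formulation already for one gas-dynamical shock.

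Several questions remain. The radius $\rho$ and the threshold $\delta$ depend only on the system, but we have not computed them for specific models. Large data and fields that are neither genuinely nonlinear nor linearly degenerate require new weights. Our optimization result covers finitely many parameters in the initial state, and distributed feedback control is open. Finally, the weights enter linearly, which should allow substantially smaller SDPs than those of Section 4.
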